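\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\def\R{\mathbb{R}}
\def\Co{\mathbb{C}}
\def\d{\,\textup{d}}
\def\Rev{\mathcal{R}_{\textup{ev}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Sharp extension on the hyperbolic paraboloid]{The sharp extension inequality on the euclidean hyperbolic paraboloid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $L^2\to L^4$ Fourier extension inequality from the hyperbolic paraboloid in $\R^3$ is known to have maximizers, and gaussians are known not to be among them. We classify these maximizers: modulo symmetries, there is exactly one. It is a positive superposition of Lorentz boosts of a gaussian, and it is the limit of an explicit iteration which converges at a geometric rate. The iteration also determines the best constant in the equivalent Strichartz inequality, which lies between $0.7180$ and $0.7184$. This settles the euclidean counterpart of a problem solved over finite fields by Gonz\'alez-Riquelme and Oliveira e Silva.
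\end{abstract}

\maketitle

\section{Introduction}
There are two nondegenerate Schr\"odinger equations in the plane, an elliptic one and a hyperbolic one, and both satisfy an $L^2\to L^4$ Strichartz inequality \cite{Str77}. In the elliptic case, Foschi \cite{Fo07} and Hundertmark--Zharnitsky \cite{HZ06} proved that the best constant is $2^{-1/2}$ and that the maximizers are gaussians. We study the best constant ${\bf H}$ and the maximizers in the hyperbolic case,
\begin{equation}\label{eq_Str}
\|e^{it\Box}f\|_{L^4(\R^3)}\leq {\bf H}\,\|f\|_{L^2(\R^2)},\qquad \Box:=\partial_{x_1}^2-\partial_{x_2}^2.
\end{equation}
The extension operator from the hyperbolic paraboloid,
\[\mathcal Ef(t,\boldsymbol x):=\int_{\R^2}e^{i(\boldsymbol x\cdot\boldsymbol\xi+t(\xi_1^2-\xi_2^2))}f(\boldsymbol\xi)\d\boldsymbol\xi,\]
satisfies $\|\mathcal Ef\|_4=2\pi\|e^{it\Box}f\|_4$ by the formula for the fundamental solution. Hence the corresponding extension inequality has best constant $2\pi{\bf H}$ and the same maximizers as \eqref{eq_Str}.\\

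Rogers--Vargas \cite{RV06} refined \eqref{eq_Str}, and Dodson--Marzuola--Pausader--Spirn \cite{DMPS18} obtained a profile decomposition, from which the existence of maximizers follows. Bruce--Oliveira e Silva--Stovall \cite{BOS26} recently extended the existence theory to $L^p$ data. An appendix to \cite{DMPS18} identified the maximizers as gaussians, but this was corrected after Carneiro--Oliveira--Sousa \cite{COS22} proved that gaussians are not even critical points. The same authors showed that the operator on two-particle functions behind the proofs in \cite{Fo07,HZ06} becomes unbounded in the hyperbolic case. This left neither a candidate for the maximizer nor a method to find one.

Over a finite field $\mathbb F_q$, with $q$ a power of an odd prime $p$, the problem was solved by Gonz\'alez-Riquelme--Oliveira e Silva \cite[Theorem 1.4]{GO24}. In null coordinates $(\eta,\zeta)$, the maximizers are the nonzero multiples of
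\begin{equation}\label{eq_FF}
\exp\big(2\pi i\,\textup{Tr}(a\eta+b\zeta+c\eta\zeta)/p\big),\qquad a,b,c\in\mathbb F_q.
\end{equation}
Further quadrics over finite fields are treated in \cite{GI26,Ro26}. The euclidean problem is singled out as open in \cite{GO24}, and again in \cite[\S1.4]{BOS26}. We solve it here.

\subsection{The sharp inequality}
We work in the null coordinates
\[x:=(x_1+x_2)/\sqrt2,\qquad y:=(x_1-x_2)/\sqrt2,\]
in which $\Box=2\partial_x\partial_y$. Let $h_n$ be the $L^2$-normalized Hermite functions, and set
\[e_n:=h_n(x_1)h_n(x_2),\qquad \Pi g:=\sum_{n\geq0}\Big(\int_{\R^2}g\,e_n\Big)e_n.\]
Let $\phi$ be the positive multiple of
\[e^{-(x^2+y^2)/2}+\frac{3}{2\sqrt5}\Big(e^{-(5x^2+y^2/5)/2}+e^{-(x^2/5+5y^2)/2}\Big)\]
with $\|\phi\|_2=1$, and consider the iteration
\begin{equation}\label{eq_iter}
f_0:=\phi,\qquad f_{j+1}:=\mathcal N(f_j),\qquad\text{where }\ \mathcal N(f):=\frac{\Pi(f^3)}{\int_{\R^2}f^3\phi}.
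\end{equation}
Our first result produces a maximizer and determines the best constant.

\begin{theorem}\label{thm1}
The sequence \eqref{eq_iter} converges in $L^2(\R^2)$ to a function $f_\star\neq0$, and $\|f_j-f_\star\|_2\leq0.09\cdot(0.97)^j$. The function $f_\star$ is a maximizer of \eqref{eq_Str}, and
\begin{equation}\label{eq_H}
{\bf H}=\Big(\frac\pi2\Big)^{\frac14}\frac{\|f_\star\|_4}{\|f_\star\|_2},\qquad 0.7180<{\bf H}<0.7184.
\end{equation}
Moreover, there is a positive measure $\varpi$ on $(0,\infty)$, invariant under $\gamma\mapsto1/\gamma$, such that
\begin{equation}\label{eq_mix}
f_\star(x,y)=\int_0^\infty e^{-(x^2/\gamma+\gamma y^2)/2}\d\varpi(\gamma).
\end{equation}
\end{theorem}

\subsection{Characterization of maximizers}
Our second and main result states that the symmetries of the problem account for all other maximizers.

\begin{theorem}\label{thm2}
A function $f\in L^2(\R^2)$ is a maximizer of \eqref{eq_Str} if and only if
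\begin{equation}\label{eq_shape}
f(x,y)=\lambda\,e^{i(ax+by+cxy)}f_\star\big(\alpha(x-x_0),\beta(y-y_0)\big),
\end{equation}
for some $\lambda\in\Co\setminus\{0\}$, $\alpha,\beta>0$ and $a,b,c,x_0,y_0\in\R$.
\end{theorem}

The phases in \eqref{eq_shape} are exactly those in \eqref{eq_FF}, and $f_\star$ takes the place of the constant function. We have not found a closed formula for $f_\star$ or ${\bf H}$. As with ground states of the Gagliardo--Nirenberg inequalities, the maximizer is identified as the unique solution of an equation. Here that equation is $\mathcal N(f)=f$, and \eqref{eq_iter} solves it to any prescribed accuracy.

The main difficulty is uniqueness. The Euler--Lagrange equation is nonlocal, and no inequality in our argument is saturated by $f_\star$, so there is no functional equation to solve. After a preliminary reduction to the span of the $e_n$, we proceed in three stages. First, the Strichartz norm has nonnegative coefficients in this basis, and in each of its Lorentz boosts. Using all of these bases at once, we show that the coefficients of a maximizer are monotone in a precise sense, which bounds the angle between the maximizer and $\phi$. Second, we restrict the problem to the line through $\phi$ and the maximizer, where the deficit is a nonnegative quartic polynomial with a double root. This forces the angle to be small. Third, $\mathcal N$ is a contraction near $\phi$. The numerical input concerns only the function $\phi$. It consists of one sum of radicals and a table of 36 explicit algebraic numbers.

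Several tools are borrowed. The conversion of $e^{it\Box}$ into free transport is the computation which underlies the Wigner transform. The use of rearrangement and of Burchard's theorem \cite{Bu96} for an affine invariant functional follows Christ \cite{Ch14}. Hermite expansions were applied to sharp Strichartz inequalities by Gon\c calves \cite{Go19}. The functional equation for the phase in \S\ref{sec_thm2} is the one in \cite[Lemma 5.1]{GO24}.\\

{\bf Overview.} In \S\ref{sec_NP}, we fix notation and state the results which we quote. In \S\ref{sec_form}, we reduce the problem to a quartic form in Hermite coefficients. The monotonicity of these coefficients is proved in \S\ref{sec_mono}, and \S\ref{sec_phi} contains the estimates for $\phi$. Theorems \ref{thm1} and \ref{thm2} are proved in \S\ref{sec_thm1} and \S\ref{sec_thm2}.

\section{Notation and preliminaries}\label{sec_NP}
\subsection{Notation}
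The norm and inner product of $L^2(\R^2)$ are denoted by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. We set
\[\Lambda(f):=4\|e^{it\Box}f\|_{L^4(\R^3)}^4,\qquad\Lambda_\ast:=\sup_{\|f\|=1}\Lambda(f)=4{\bf H}^4.\]
A maximizer is a nonzero $f$ with $\Lambda(f)=\Lambda_\ast\|f\|^4$. The closed {\it real} span of the orthonormal functions $e_n$ is denoted by $\mathcal R$, and that of the $e_{2k}$ by $\Rev$. We write $w_k:=4^{-k}\binom{2k}{k}$, so that $(1-s)^{-1/2}=\sum_kw_ks^k$ and $w_k^2\leq1/(\pi k)$.

Schur's test states that a symmetric matrix $S$ has norm at most $C$ on $\ell^2$ if there are numbers $p_l>0$ with $\sum_l|S_{kl}|p_l\leq Cp_k$ for all $k$.

\subsection{Hermite functions and boosts}
For $|\tau|<1$, Mehler's formula \cite[Lemma 1.1.1]{Th93} reads
\begin{equation}\label{eq_Mehler}
G_\tau:=\sum_{n\geq0}\tau^ne_n=\frac{e^{-(x^2/\gamma+\gamma y^2)/2}}{\sqrt{\pi(1-\tau^2)}},\qquad\gamma=\gamma(\tau):=\frac{1+\tau}{1-\tau}.
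\end{equation}
The functions $G_\tau$ span a dense subspace of $\mathcal R$, since a power series which vanishes on $(-1,1)$ is zero. The Lorentz boosts
\[B_sf(x,y):=f(e^{-s}x,e^sy)\]
permute the $G_\tau$ transitively, up to positive factors, and so they preserve $\mathcal R$. Their generator is $D=-(x_1\partial_{x_2}+x_2\partial_{x_1})$, and the recurrence relations for Hermite functions give
\begin{equation}\label{eq_D}
De_n=(n+1)e_{n+1}-ne_{n-1}.
\end{equation}
The reflection $x\leftrightarrow y$ maps $e_n$ to $(-1)^ne_n$ and conjugates $B_s$ to $B_{-s}$.

\subsection{Rearrangement}
Let $F^\ast$ denote the symmetric decreasing rearrangement of $|F|$. The Brascamp--Lieb--Luttinger inequality \cite{BLL74} states that, for real numbers $a_j,b_j$,
\begin{equation}\label{eq_BLL}
\iint_{\R^2\times\R^2}\prod_j|F_j(a_jz+b_jh)|\d z\d h\leq\iint_{\R^2\times\R^2}\prod_jF_j^\ast(a_jz+b_jh)\d z\d h.
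\end{equation}
In particular, $I(E_1,E_2,E_3):=\iint{\bf 1}_{E_1}(z){\bf 1}_{E_2}(z'){\bf 1}_{E_3}(z+z')\d z\d z'$ does not decrease if each set is replaced by the centered disc of the same area.

\begin{theorem}[Burchard \cite{Bu96}]\label{thm_Bu}
Suppose that the radii of these three discs are finite and satisfy the strict triangle inequalities, and that $I$ is unchanged by the replacement. Then there is a centered ellipse $E$ such that $E_j=z_j+r_jE$ up to null sets, with $r_j>0$ and $z_1+z_2=z_3$.
\end{theorem}

\section{The quartic form}\label{sec_form}
\subsection{Collinear quadruples}
Let $\mathcal Pf(x,v):=(2\pi)^{-1/2}\int_\R f(x,y)e^{-ivy}\d y$ be the partial Fourier transform, which is unitary. For $\theta\in\R$, set
\[Q_\theta(F):=\iint_{\R^2\times\R^2}F(z)\overline{F(z+h)F(z+\theta h)}F(z+(1+\theta)h)\d z\d h.\]

\begin{proposition}\label{prop_Q}
Let $f\in L^2(\R^2)$ and $F=\mathcal Pf$. The function $\theta\mapsto Q_\theta(F)$ is continuous, $|Q_\theta(F)|\leq\min\{1,\theta^{-2}\}\|F\|^4$, and
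\begin{equation}\label{eq_Q}
\Lambda(f)=\frac1\pi\int_\R Q_\theta(F)\d\theta.
\end{equation}
\end{proposition}
\begin{proof}
The two bounds follow from Cauchy--Schwarz, by pairing the first factor with the second and with the third, respectively. They also hold for four different functions, so we may assume that $F\in C_c^\infty$. Continuity is then clear. We have
\begin{equation}\label{eq_transport}
\mathcal P(e^{it\Box}f)(x,v)=F(x-2tv,v)=:g_{t,x}(v).
\end{equation}
Plancherel's identity in the variable $y$ yields
\[\|e^{it\Box}f\|_4^4=\frac1{2\pi}\int_{\R^5}g_{t,x}(v)\overline{g_{t,x}(v+a)g_{t,x}(v+b)}g_{t,x}(v+a+b)\d v\d a\d b\d x\d t.\]
Substitute $z=(x-2tv,v)$, $h=(-2ta,a)$ and $b=\theta a$. Since $\textup dz\d h\d\theta=2\d v\d a\d b\d x\d t$, identity \eqref{eq_Q} follows.
\end{proof}

\begin{remark}
Proposition \ref{prop_Q} gives $\Lambda_\ast\leq4/\pi$. The gaussian $e_0$ has $Q_\theta(\mathcal Pe_0)=(1+\theta^2)^{-1}$, and so $\Lambda(e_0)=1$. Neither value is sharp.
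\end{remark}

Every $Q_\theta(F)/\|F\|^4$ is invariant under invertible affine changes of variables in $F$, and under multiplication of $F$ by characters. By \eqref{eq_BLL},
\begin{equation}\label{eq_chain}
\Re\, Q_\theta(F)\leq Q_\theta(|F|)\leq Q_\theta(F^\ast),\quad\text{for every }\theta\in\R.
\end{equation}

\subsection{Hermite coefficients}
From \eqref{eq_Mehler}, we obtain
\begin{equation}\label{eq_PG}
\mathcal PG_\tau(z)=\pi^{-1/2}(1+\tau)^{-1}e^{-|z|^2/(2\gamma)}.
\end{equation}
Centered gaussians span a dense subspace of the radial functions, so $\mathcal P$ maps $\mathcal R$ onto the space of real radial functions. Under $\mathcal P$, boosts become unitary dilations. By \eqref{eq_chain}, the supremum $\Lambda_\ast$ may be computed within $\mathcal R$.

Let $F=\mathcal Pf$ be radial and $T:=(1+4t^2)^{1/2}$. Then $F(x-2tv,v)=F(x/T,T(v-v_0))$ with $v_0=2tx/T^2$. By \eqref{eq_transport}, $|e^{it\Box}f|(x,y)=T^{-1}|f|(x/T,y/T)$. Integrating in $t$,
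\begin{equation}\label{eq_L4}
\Lambda(f)=2\pi\int_{\R^2}f^4,\quad\text{for every }f\in\mathcal R.
\end{equation}
For $g_1,\ldots,g_4\in\mathcal R$, we accordingly write $\Lambda(g_1,g_2,g_3,g_4):=2\pi\int g_1g_2g_3g_4$. By H\"older's inequality, this form is bounded by $\Lambda_\ast\prod_j\|g_j\|$. Every maximizer $f\in\mathcal R$ satisfies
\begin{equation}\label{eq_EL}
\Lambda(f,f,f,g)=\Lambda_\ast\|f\|^2\langle f,g\rangle,\quad\text{for every }g\in\mathcal R.
\end{equation}
The key property of the basis $(e_n)$ is that
\begin{equation}\label{eq_pos}
\Lambda(e_k,e_l,e_m,e_n)=2\pi\Big(\int_\R h_kh_lh_mh_n\Big)^2\geq0.
\end{equation}
These coefficients vanish if $k+l+m+n$ is odd. By \eqref{eq_pos} and the boundedness of $\Lambda$, its expansion in the basis $(e_n)$ converges absolutely.

The coefficients have an explicit generating function. Writing $\gamma_j=\gamma(\tau_j)$, a gaussian integral gives
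\begin{equation}\label{eq_gen}
\Lambda(G_{\tau_1},G_{\tau_2},G_{\tau_3},G_{\tau_4})=4\Big(\sum_{j=1}^4\gamma_j\cdot\sum_{j=1}^4\gamma_j^{-1}\cdot\prod_{j=1}^4(1-\tau_j^2)\Big)^{-\frac12}.
\end{equation}
If $\tau_1=\tau_2=0$, then this equals $(1-(\tau_3+\tau_4)^2/4)^{-1/2}$, whence
\begin{equation}\label{eq_00}
\Lambda(e_0,e_0,e_m,e_n)=w_{(m+n)/2}\,2^{-(m+n)}\binom{m+n}{m}>0,\quad\text{if }m+n\text{ is even}.
\end{equation}
In general, let $A:=\gamma_1+\gamma_2+\gamma_3$, $A':=\gamma_1^{-1}+\gamma_2^{-1}+\gamma_3^{-1}$, and
\[\tau_+:=\frac{A-1}{A+1},\qquad\tau_-:=\frac{1-A'}{1+A'},\qquad C:=\Big(1-\tfrac14(\tau_1+\tau_2+\tau_3-\tau_1\tau_2\tau_3)^2\Big)^{-\frac12}.\]
Then $|\tau_\pm|<1$, and \eqref{eq_gen} equals $C\,((1-\tau_+\tau_4)(1-\tau_-\tau_4))^{-1/2}$. Expanding in powers of $\tau_4$,
\begin{equation}\label{eq_Leg}
\Lambda(G_{\tau_1},G_{\tau_2},G_{\tau_3},e_n)=C\sum_{j=0}^nw_jw_{n-j}\tau_+^j\tau_-^{n-j}=\frac C\pi\int_0^\pi(\tau_+\cos^2\omega+\tau_-\sin^2\omega)^n\d\omega.
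\end{equation}

\subsection{Existence}
Let $\mathcal M$ be the set of maximizers $f\in\mathcal R$ with $\mathcal Pf\geq0$. This set is invariant under boosts. The next result follows from \eqref{eq_chain} and \cite[Theorem 1.1]{BOS26}, but there is a short direct proof.

\begin{lemma}\label{lem_exist}
The set $\mathcal M$ is nonempty.
\end{lemma}
\begin{proof}
By \eqref{eq_chain}, there is a maximizing sequence of unit vectors $g_j\in\mathcal R$ such that $F_j=\mathcal Pg_j$ is a nonnegative, nonincreasing function of $r=|z|$. Apply Hausdorff--Young to \eqref{eq_L4}, substitute $v=|x|s$, and use Minkowski's inequality. Since $(1+s^2)^{-2/3}$ is integrable,
\[\Lambda(g_j)\lesssim\int_\R\Big(\int_\R F_j\big(|x|\sqrt{1+s^2}\big)^{\frac43}|x|\d s\Big)^3\d x\lesssim\int_0^\infty r^3F_j(r)^4\d r\lesssim\sup_{r>0}\,(rF_j(r))^2.\]
After a boost, $F_j\gtrsim1$ on the unit disc, and so $\langle g_j,e_0\rangle\gtrsim1$. Along a subsequence, $g_j$ converges weakly to some $f\neq0$ with $\mathcal Pf\geq0$. Let $\psi_j:=g_j-f$.

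The $m$-th row sum of the matrix \eqref{eq_00} is at most $2w_{\lceil m/2\rceil}$, which tends to zero. By Schur's test, multiplication by $e_0$ is a compact operator from $\mathcal R$ to $L^2$. Applying boosts, the same holds for every $G_\tau$, and by density for $f$. Thus $\|f\psi_j\|\to0$, and $\Lambda(g_j)=\Lambda(f)+\Lambda(\psi_j)+o(1)$. It follows that $1\leq\|f\|^4+(1-\|f\|^2)^2$, which forces $\|f\|=1$. Hence $g_j\to f$ in norm.
\end{proof}

\section{Monotonicity of the coefficients}\label{sec_mono}

\begin{proposition}\label{prop_mono}
Let $f\in\mathcal M$. After a boost, $f=\sum_kc_{2k}e_{2k}$ belongs to $\Rev$, and
\[c_0\geq\frac{c_2}{w_1}\geq\frac{c_4}{w_2}\geq\cdots\geq0.\]
\end{proposition}
\begin{proof}
Let $c_n(s):=\langle B_sf,e_n\rangle$. By \eqref{eq_D},
\begin{equation}\label{eq_ode}
c_n'=nc_{n-1}-(n+1)c_{n+1}.
\end{equation}
Since $\mathcal Pf\geq0$, we have $c_0(s)>0$. Since dilations converge weakly to zero, $c_0(s)\to0$ as $|s|\to\infty$.

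Fix $s$. By \eqref{eq_pos}, the function $\tilde f:=\sum_n|c_n(s)|e_n$ satisfies $\Lambda(\tilde f)\geq\Lambda(B_sf)$. Equality must hold, so no term in the expansion of $\Lambda(B_sf)$ is negative. By \eqref{eq_00}, $c_m(s)c_n(s)\geq0$ whenever $m+n$ is even. Thus the even coefficients are nonnegative, and the odd coefficients have a common sign. Moreover, $\tilde f$ is a maximizer, and \eqref{eq_EL} with $g=e_1$ gives
\[\Lambda_\ast\|f\|^2|c_1(s)|\geq3c_0(s)^2\Lambda(e_0,e_0,e_n,e_1)|c_n(s)|,\quad\text{for every odd }n.\]
Consequently, if $c_1(s)=0$, then $B_sf\in\Rev$.

Now $c_0'=-c_1$. If $s_0$ is a critical point of $c_0$, then $B_{s_0}f$ is invariant under $x\leftrightarrow y$, and so $c_0(s_0+s)=c_0(s_0-s)$ for all $s$. Two distinct critical points would make $c_0$ periodic, which is impossible. Hence the maximum of $c_0$ is its only critical point, and after a boost it occurs at $s=0$. Then $f\in\Rev$, and $c_1(s)>0$ for all $s>0$. For odd $n$, it follows that $c_n(0)=0$ and $c_n(s)\geq0$ for $s>0$, so that $c_n'(0)\geq0$. By \eqref{eq_ode} with $n=2k-1$, this says that $2kc_{2k}(0)\leq(2k-1)c_{2k-2}(0)$. To conclude, note that $w_k/w_{k-1}=(2k-1)/(2k)$.
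\end{proof}

The sequence $(w_k)$ is not square summable, but the following sum is finite.

\begin{lemma}\label{lem_W}
It holds that $\displaystyle\sum_{k,l,m\geq0}w_kw_lw_m\Lambda(e_{2k},e_{2l},e_{2m},e_0)<2.24$.
\end{lemma}
\begin{proof}
The probability measure $\pi^{-1}(1-\tau^2)^{-1/2}\d\tau$ on $(-1,1)$ is even, and its moment of order $2k$ is $w_k$. By \eqref{eq_Mehler}, the integral of $G_\tau$ against it is
\[W(x,y):=\pi^{-\frac32}\int_0^\infty e^{-(x^2/\gamma+\gamma y^2)/2}\frac{\textup d\gamma}{2\gamma}=\pi^{-\frac32}K_0(|xy|),\]
where $K_0$ is the modified Bessel function. By Tonelli's theorem, the sum in question equals
\[2\pi\int_{\R^2}W^3e_0=\frac8{\pi^4}\int_0^\infty K_0(r)^3\int_0^\infty e^{-(x^2+r^2/x^2)/2}\frac{\textup dx}{x}\d r=\frac8{\pi^4}\int_0^\infty K_0(r)^4\d r.\]
It is proved in \cite[\S4.4]{BBBG08} that $\int_0^\infty K_0^4=\frac{\pi^4}4\sum_{k\geq0}w_k^4$. Finally, $\sum_{k\leq4}w_k^4<1.0975$ and $\sum_{k\geq5}(\pi k)^{-2}<0.0225$.
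\end{proof}

\section{An approximate maximizer}\label{sec_phi}
By \eqref{eq_Mehler}, $\phi=U/\|U\|$, where
\[U:=\tfrac12G_0+\tfrac14G_{2/3}+\tfrac14G_{-2/3}=\sum_{k\geq0}U_ke_{2k},\qquad U_0=1,\quad U_k=\tfrac12\big(\tfrac49\big)^k\ \ (k\geq1).\]
In particular, $\|U\|^2=69/65$.

\begin{proposition}\label{prop_phi}
It holds that $1.0634<\Lambda(\phi)<1.0635$. For every unit vector $g\in\Rev$ orthogonal to $\phi$,
\begin{equation}\label{eq_rhomu}
|\Lambda(\phi,\phi,\phi,g)|\leq\rho:=0.015,\qquad\Lambda(\phi,\phi,g,g)\leq\mu:=0.236.
\end{equation}
\end{proposition}

We prove this in three steps.\\

{\it Step 1: Explicit values.}
By \eqref{eq_gen},
\[\Lambda(U)=\frac14+\frac{81}{3200}+\frac{243}{8320}+\frac{87}{160\sqrt2}+\frac9{16\sqrt5}+\frac{81}{64\sqrt{35}}+\frac{81}{160\sqrt{133}}=1.19839\ldots,\]
and so $\Lambda(\phi)=(65/69)^2\Lambda(U)=1.06347\ldots$. Define
\[M_{kl}:=\Lambda(U,U,e_{2k},e_{2l})\geq0,\qquad\Gamma_k(\sigma):=\sum_{l\geq0}M_{kl}\sigma^{2l}\quad(0\leq\sigma\leq1).\]
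For $\sigma<1$, parity gives $\Gamma_k(\sigma)=\Lambda(U,U,G_\sigma,e_{2k})$. This is a positive combination of the finite sums \eqref{eq_Leg}, with $n=2k$, $\tau_1,\tau_2\in\{0,\pm\frac23\}$ and $\tau_3=\sigma$. By monotone convergence, the same formula holds for $\sigma=1$, where $\gamma_3=\infty$ and $\tau_+=1$. The integral in \eqref{eq_Leg} shows that
\begin{equation}\label{eq_dec}
\Gamma_{k+1}(\sigma)\leq\Gamma_k(\sigma),\quad\text{for all }k\geq0\text{ and }0\leq\sigma\leq1.
\end{equation}
Evaluating the finite sums gives the following values, each with an error smaller than $10^{-4}$.
{\small
\[\begin{array}{c|ccccccccc}
k&0&1&2&3&4&5&6&7&8\\\hline
\Gamma_k(0)&1.0730&0.2060&0.0769&0.0356&0.0182&0.0098&0.0055&0.0032&0.0019\\
\Gamma_k(2/3)&1.1838&0.3011&0.1357&0.0714&0.0406&0.0242&0.0150&0.0096&0.0062\\
\Gamma_k(4/5)&1.2504&0.3632&0.1856&0.1098&0.0695&0.0459&0.0312&0.0216&0.0152\\
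\Gamma_k(1)&1.4332&0.5569&0.3844&0.3076&0.2636&0.2345&0.2136&0.1975&0.1847
\end{array}\]}
The bounds below allow for this error.\\

{\it Step 2: The first estimate in \eqref{eq_rhomu}.}
Let
\[N_k:=\Lambda(U,U,U,e_{2k})=\tfrac12\big(\Gamma_k(0)+\Gamma_k(\tfrac23)\big),\qquad r_k:=N_k-1.129\,U_k.\]
The table gives $(\sum_{k\leq8}r_k^2)^{1/2}<0.0153$ and $N_8<0.0042$. If $\tau_1,\tau_2,\tau_3\in\{0,\pm\frac23\}$, then $A,A'\in[\frac35,15]$, and so $|\tau_\pm|\leq\frac78$. By \eqref{eq_Leg}, $N_{k+1}\leq\frac{49}{64}N_k$. For $k\geq8$, both $N_k$ and $1.129\,U_k$ therefore lie between $0$ and $0.0042\,(49/64)^{k-8}$. Hence $(\sum_{k>8}r_k^2)^{1/2}<0.0051$, and $\|r\|_{\ell^2}<0.0162$. Since $g$ is orthogonal to $U$,
\[|\Lambda(\phi,\phi,\phi,g)|\leq(65/69)^{3/2}\|r\|_{\ell^2}<0.015.\]

{\it Step 3: The second estimate in \eqref{eq_rhomu}.}
Let $V_k:=U_k$ for $k\leq4$ and $V_k:=0$ for $k\geq5$, and set
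\[S_{kl}:=M_{kl}-1.06\,V_kV_l.\]
We claim that $S$ has norm at most $\frac14$. First, $S_{kl}\geq0$ whenever $k,l\geq1$. Indeed, only $1\leq k,l\leq4$ need to be checked, and there \eqref{eq_pos} and \eqref{eq_00} give
\[M_{kl}\geq w_{k+l}4^{-(k+l)}\binom{2k+2l}{2k}\geq0.265\big(\tfrac49\big)^{k+l}=1.06\,V_kV_l.\]
The remaining entries are $S_{k0}=\Gamma_k(0)-1.06\,V_k$. We apply Schur's test with
\[p_0:=0.8,\qquad p_l:=1+4\big(\tfrac{16}{25}\big)^l-3\big(\tfrac49\big)^l\geq1\quad(l\geq1).\]
Let $\Sigma_k:=\sum_l|S_{kl}|p_l$. For $k\geq1$,
\[\Sigma_k=0.8|S_{k0}|+\Gamma_k(1)+4\Gamma_k(\tfrac45)-3\Gamma_k(\tfrac23)-2\Gamma_k(0)-1.06\,V_k\sum_{l=1}^4U_lp_l,\]
and the last sum equals $0.8055\ldots$. Since $p_l\leq1.43$ for $l\geq5$,
\[\Sigma_0\leq\sum_{l=0}^4|S_{l0}|p_l+1.43\Big(\Gamma_0(1)-\sum_{l=0}^4\Gamma_l(0)\Big).\]
The table now yields the following upper bounds.
\[\begin{array}{c|cccccccc}
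k&0&1&2&3&4&5&6&7\\\hline
\Sigma_k/p_k\leq&0.240&0.238&0.247&0.244&0.239&0.244&0.231&0.217
\end{array}\]
For $k\geq8$, we use \eqref{eq_dec} to get
\[\Sigma_k\leq\Gamma_k(1)+4\Gamma_k(\tfrac45)\leq\Gamma_8(1)+4\Gamma_8(\tfrac45)<0.247<\tfrac14p_k.\]
This proves the claim. Identify $V$ with $\sum_kV_ke_{2k}$. Since $g$ is orthogonal to $U$, we have $\langle V,g\rangle^2\leq\|U-V\|^2<0.000094$. Therefore
\[\Lambda(\phi,\phi,g,g)\leq\tfrac{65}{69}\big(\tfrac14+1.06\langle V,g\rangle^2\big)<0.236.\]
This completes the proof of Proposition \ref{prop_phi}.\qed

\section{Proof of Theorem \ref{thm1}}\label{sec_thm1}
Along with Theorem \ref{thm1}, we prove that
\begin{equation}\label{eq_M}
\mathcal M=\{cB_sf_\star:\,c>0,\ s\in\R\}.
\end{equation}
Let $f\in\mathcal M$, which exists by Lemma \ref{lem_exist}, and apply the boost from Proposition \ref{prop_mono}. Note that $\Lambda_\ast\geq\Lambda(\phi)>1.0634$. The proof has four steps.\\

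{\it Step 1: A first bound for the angle between $f$ and $\phi$.}
Normalize $c_0=1$ and let $\vartheta:=2c_2\in[0,1]$. By Proposition \ref{prop_mono}, $0\leq c_{2k}\leq\vartheta w_k$ for all $k\geq1$. In the expansion of $\Lambda(f,f,f,e_0)$, every term other than $\Lambda(e_0)=1$ contains such a coefficient. By \eqref{eq_EL} and Lemma \ref{lem_W},
\[\Lambda_\ast\|f\|^2=\Lambda(f,f,f,e_0)\leq1+1.24\,\vartheta.\]
On the other hand, $\langle f,U\rangle\geq1+c_2U_1=1+\vartheta/9$. The function $(1+1.24\,\vartheta)(1+\vartheta/9)^{-2}$ is increasing on $[0,1]$, and so
\[\frac{\|f\|^2}{\langle f,\phi\rangle^2}\leq\frac{69}{65}\cdot\frac{2.24\cdot0.81}{1.0634}<1.812.\]
We now change the normalization and write
\[f=\phi+\delta g,\qquad g\in\Rev,\quad\|g\|=1,\quad\langle g,\phi\rangle=0,\quad\delta\geq0.\]
We have shown that $\delta<0.902$.\\

{\it Step 2: The angle is small.}
We prove that
\begin{equation}\label{eq_small}
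\delta<0.09\qquad\text{and}\qquad\Lambda_\ast<1.0653.
\end{equation}
Both are clear if $\delta=0$, so let $\delta>0$. Let $a_j:=2\pi\int\phi^{4-j}g^j$. By Proposition \ref{prop_phi} and Cauchy--Schwarz,
\[|a_1|\leq\rho,\qquad0\leq a_2\leq\mu,\qquad a_3^2\leq\mu a_4,\qquad0\leq a_4\leq\Lambda_\ast.\]
Set $\varepsilon:=\Lambda_\ast-a_0\geq0$, $\kappa:=\Lambda_\ast-3a_2$ and $\eta:=\Lambda_\ast-a_4\leq\Lambda_\ast$. Then $\kappa\geq\Lambda_\ast-0.708>0.3554$. The polynomial
\[\Psi(s):=\Lambda_\ast(1+s^2)^2-\Lambda(\phi+sg)=\varepsilon-4a_1s+2\kappa s^2-4a_3s^3+\eta s^4\]
is nonnegative and vanishes at $s=\delta$. Thus $\Psi(\delta)=\Psi'(\delta)=0$ and $\Psi''(\delta)\geq0$. Evaluating $\Psi-\frac s4\Psi'$, $3\Psi-s\Psi'$ and $\frac s4\Psi''-\frac12\Psi'$ at $s=\delta$, we obtain
\begin{align}
a_3\delta^3&=\varepsilon-3a_1\delta+\kappa\delta^2,\label{eq_A}\\
\eta\delta^4&=3\varepsilon-8a_1\delta+2\kappa\delta^2,\label{eq_B}\\
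\kappa\delta&\leq2a_1+\eta\delta^3.\label{eq_C}
\end{align}

Suppose first that $0.5\leq\delta<0.902$. By \eqref{eq_A},
\[a_3\delta\geq\kappa-3\rho/\delta>0.2654,\quad\text{and so}\quad a_3^2\delta^2>0.070.\]
By \eqref{eq_B}, $\eta\delta^2\geq2\kappa-8\rho/\delta$. Since $\delta^2<2$ and $\Lambda_\ast>1.0634$,
\[a_3^2\delta^2\leq\mu(\Lambda_\ast-\eta)\delta^2\leq0.236\Big(1.0634(\delta^2-2)+1.416+\frac{0.12}\delta\Big).\]
The right-hand side is increasing on $[0.5,0.902]$, and it is less than $0.068$ at the right endpoint. This is a contradiction.

Suppose next that $0.09\leq\delta\leq0.5$. From \eqref{eq_C} we get $\Lambda_\ast(\delta-\delta^3)\leq0.03+0.708\,\delta$, and therefore
\[0.3554\,\delta-1.0634\,\delta^3\leq0.03.\]
The left-hand side is concave and exceeds $0.031$ at both endpoints. This is again a contradiction, and so $\delta<0.09$.

Finally, \eqref{eq_B} and $\eta\leq4/\pi$ give
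\[3\varepsilon\leq0.12\,\delta-0.7108\,\delta^2+\tfrac4\pi(0.09)^4<0.0052.\]
Since $a_0<1.0635$, this proves \eqref{eq_small}.\\

{\it Step 3: Contraction.}
Let $r:=0.09$ and $\nu:=0.502>(\mu\Lambda_\ast)^{1/2}$. Consider the closed convex set
\[\mathcal B:=\{\phi+\psi:\,\psi\in\Rev,\ \langle\psi,\phi\rangle=0,\ \|\psi\|\leq r\}.\]
Let $u=\phi+\psi\in\mathcal B$, and let $g,g'\in\Rev$ now be arbitrary unit vectors orthogonal to $\phi$. We expand in powers of $\psi$, and bound each term with at least two factors $\phi$ by \eqref{eq_rhomu}. Terms with exactly one factor $\phi$ are bounded by Cauchy--Schwarz, as in
\[|\Lambda(\phi,\psi,g,g')|\leq\Lambda(\phi,\phi,g,g)^{\frac12}\Lambda(\psi,\psi,g',g')^{\frac12}\leq\nu r.\]
Using also $\Lambda(\phi,\phi,\psi,\psi)\geq0$, we find that
\begin{align*}
\Lambda(u,u,u,\phi)&\geq\Lambda(\phi)-3\rho r-\nu r^3>1.058,\\
|\Lambda(u,u,u,g)|&\leq\rho+3\mu r+3\nu r^2+\Lambda_\ast r^3<0.092,\\
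|\Lambda(u,u,g',g)|&\leq\mu+2\nu r+\Lambda_\ast r^2<0.336,\\
|\Lambda(u,u,g',\phi)|&\leq\rho+2\mu r+\nu r^2<0.062.
\end{align*}
By parity, $\mathcal N(u)\in\Rev$. Moreover, $\langle\mathcal N(u),\phi\rangle=1$ and
\begin{equation}\label{eq_N}
\langle\mathcal N(u),g\rangle=\frac{\Lambda(u,u,u,g)}{\Lambda(u,u,u,\phi)}.
\end{equation}
Since $0.092/1.058<r$, the map $\mathcal N$ sends $\mathcal B$ into itself. The derivative of \eqref{eq_N} in the direction $g'$ is bounded in absolute value by
\[\frac{3\cdot0.336+3\cdot0.062\,r}{1.058}<0.97.\]
Hence $\mathcal N$ is a contraction of $\mathcal B$. It has a unique fixed point $f_\star\in\mathcal B$, and $\|f_j-f_\star\|\leq r\,(0.97)^j$.

By Step 2, $f\in\mathcal B$. By \eqref{eq_EL}, $\mathcal N(f)=f$. Therefore $f=f_\star$. This shows that $f_\star$ is a maximizer, and it proves \eqref{eq_M}. The formula in \eqref{eq_H} follows from \eqref{eq_L4}, and the bounds follow from $1.0634<4{\bf H}^4<1.0653$.\\

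{\it Step 4: Superposition of gaussians.}
Identity \eqref{eq_Leg} can be written as
\[2\pi\,\Pi(G_{\tau_1}G_{\tau_2}G_{\tau_3})=\frac C\pi\int_0^\pi G_{\tau_+\cos^2\omega+\tau_-\sin^2\omega}\d\omega.\]
By induction, $f_j=\int G_\tau\d m_j(\tau)$ for a positive measure $m_j$ with compact support in $(-1,1)$. The total masses $\langle f_j,e_0\rangle$ are bounded. If $m$ is a weak limit point of $(m_j)$ on $[-1,1]$, then
\[\langle f_\star,e_n\rangle=\int\tau^n\d m(\tau),\quad\text{for every }n\geq0.\]
The odd moments vanish, so $m$ is even. The even moments tend to zero, so $m$ has no atoms at $\pm1$. As $\sigma\uparrow1$, the functions $\int_{|\tau|\leq\sigma}G_\tau\d m(\tau)$ increase pointwise. They also converge to $f_\star$ in $L^2$, by dominated convergence of their coefficients. Hence $f_\star=\int G_\tau\d m(\tau)$ almost everywhere, which is \eqref{eq_mix} after the substitution $\gamma=\gamma(\tau)$. This completes the proof of Theorem \ref{thm1}.\qed

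\section{Proof of Theorem \ref{thm2}}\label{sec_thm2}
Let $F_\star:=\mathcal Pf_\star$. By \eqref{eq_PG} and Step 4 of \S\ref{sec_thm1}, $F_\star$ is a positive, continuous and strictly decreasing function of $|z|\in(0,\infty)$. The partial Fourier transform of \eqref{eq_shape} is
\[\lambda\beta^{-1}e^{iax-i(v-b-cx)y_0}F_\star\big(\alpha(x-x_0),(v-b-cx)/\beta\big).\]
Every invertible matrix is an orthogonal matrix times a lower triangular matrix with positive diagonal. Since $F_\star$ is radial, the functions \eqref{eq_shape} therefore correspond exactly to the functions
\begin{equation}\label{eq_orbit}
F(z)=\lambda'e^{i\xi\cdot z}F_\star(Lz),
\end{equation}
where $\lambda'\neq0$, $\xi\in\R^2$, and $L$ is an invertible affine map. All of these are maximizers, by the invariances of $Q_\theta$.

Conversely, let $f$ be a maximizer and $F=\mathcal Pf$. By \eqref{eq_Q} and \eqref{eq_chain}, $\mathcal P^{-1}F^\ast\in\mathcal M$. By \eqref{eq_M}, $F^\ast$ is a positive multiple of a dilate of $F_\star$. Moreover, equality holds throughout \eqref{eq_chain} for almost every $\theta$, and so for every $\theta$ by continuity. We use only $\theta=1$, for which
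\[Q_1(F)=\frac14\iint F(z)F(z')\overline{F\big(\tfrac{z+z'}2\big)}^{\,2}\d z\d z'.\]

{\it Step 1: The modulus.}
For $0<s<\sup F^\ast$, let $E_s:=\{|F|>s\}$, and write its area as $\pi R(s)^2$. The function $R$ is continuous and strictly decreasing, so $s\mapsto{\bf 1}_{E_s}$ is continuous in $L^1$. By the layer cake formula,
\[Q_1(|F|)=\frac12\iiint I(E_s,E_{s'},2E_{s''})\,s''\d s\d s'\d s''.\]
Since $Q_1(|F|)=Q_1(F^\ast)$, the integrand is unchanged by rearrangement for almost every triple $(s,s',s'')$, and hence for every triple. Take $s=s'<s''$. The radii $R(s),R(s),2R(s'')$ satisfy the strict triangle inequalities. By Theorem \ref{thm_Bu}, $E_s$ and $E_{s''}$ are homothetic ellipses with the same center. This holds for all $s<s''$, and so $|F|=F^\ast\circ L$ for an area preserving affine map $L$.\\

{\it Step 2: The phase.}
In particular, $F\neq0$ almost everywhere. Let $\omega:=F/|F|$. The identity $\Re\,Q_1(F)=Q_1(|F|)$ forces
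\begin{equation}\label{eq_phase}
\omega(z)\omega(z')=\omega\big(\tfrac{z+z'}2\big)^2,\quad\text{for almost every }(z,z').
\end{equation}
Integrating in $z'$ against a test function $\chi$ with $\int\omega\chi\neq0$ shows that $\omega$ has a continuous representative. For this representative, \eqref{eq_phase} holds everywhere, and so $\omega(z)\omega(z')=\omega(z+z')\omega(0)$. Thus $\omega/\omega(0)$ is a continuous character of $\R^2$, and $F$ has the form \eqref{eq_orbit}. This completes the proof of Theorem \ref{thm2}.\qed

\end{document}
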